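\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[ruled,vlined]{algorithm2e}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Product replacement mixes on every permutation action\\
in polylogarithmically many steps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a finite group, given by a generating set $X$, which acts on a set
of at most $m$ points. The action need not be known. We show that the product
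replacement algorithm, run with $N\ge(|X|\log m)^C$ slots, returns after
$O(N\log(mN))$ steps an element that sends each point to a nearly uniformly
distributed point of its orbit. The order of $G$ plays no part. In particular,
from arbitrary generators of $A_n$ or $S_n$, in any representation, one obtains
almost $j$-wise uniform permutations with a number of multiplications polynomial
in $|X|$, $j$ and $\log n$. Earlier bounds were polynomial in $n$.
\end{abstract}
\noindent
{\bf 2020 AMS Classification:} Primary 20P05; Secondary 20B30, 20-08, 60B15, 05C48

\section{Introduction}

Linton, Niemeyer and Praeger \cite{LNP} showed that key elements of $S_n$, acting
on $k$-element subsets, can be identified by following just a few points. Like
many algorithms for large-base groups, theirs draws on a supply of random group
elements whose cost is left as a parameter. In practice that supply is the product
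replacement algorithm \cite{CLMNO}, and the known analyses of it require at least
about $\log|G|$ steps. We prove that far fewer steps suffice when the random
element is judged by where it sends a few points.

\begin{theorem}\label{thm:short}
There are positive absolute constants $C$ and $c$ with the following property.
Let $G$ be a finite group with a generating set $X$ containing $1$, acting
transitively on a set $\Lambda$ of $m\ge3$ points. Run product replacement with
$N\ge(|X|\log m)^C$ slots for $\lceil CN\log(mN)\rceil$ steps, and let $g$ be the
output. Then, for every $x\in\Lambda$, the distribution of $x^g$ is within
$2N^{-c}$ of the uniform distribution in total variation.
\end{theorem}

The algorithm never looks at $\Lambda$. So we may take $\Lambda$ to be an orbit
on $j$-tuples of points, or an action which exists but has not yet been found,
such as the natural action of a hidden symmetric group. For $N\le m$ the number
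of steps is best possible up to the constant $C$, see Remark~\ref{rem:main}(a).

A permutation group of degree $n$ is `small-base' if $\log|G|$ is polylogarithmic
in $n$. For such groups, polylogarithmically many multiplications are known to
produce random elements \cite{Babai,Seress}. For large-base groups $\log|G|$ can
be of order $n\log n$. A run of $T$ steps has at most $(4N^2)^T$ outcomes, so a
short run cannot give an element that is nearly uniform in such a group.
Theorem~\ref{thm:short} shows that this obstacle is invisible on any
polylogarithmic number of points. It follows from the more detailed
Theorem~\ref{thm:main}, which also analyses a second algorithm, using
$O(|X|\ell^5+\ell^{11})$ operations, where $\ell=O(\log(m|X|/\varepsilon))$ and
$\varepsilon$ is the error.

\subsection{Context of our results}

Babai \cite{Babai} gave the first polynomial-time method for producing nearly
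uniform elements of a black box group, using $O(\log^5|G|)$ operations. Dixon
\cite{Dixon}, following Cooperman, reduced this to $O(\log^2|G|)$. Product
replacement was introduced by Celler, Leedham-Green, Murray, Niemeyer and O'Brien
\cite{CLMNO}, and is usually run for very few steps. Diaconis and Saloff-Coste
\cite{DSC} gave general bounds for its mixing time, and Pak \cite{Pak} proved a
bound polynomial in $\log|G|$ when the number of slots is somewhat larger than
$\log|G|$. Lubotzky and Pak \cite{LP} showed that the underlying walk mixes
rapidly if $\mathrm{Aut}(F_N)$ has property~(T), and this property was established
for $N\ge6$ in \cite{KKN}. All these results concern uniformity on $G$ or on
generating tuples of $G$, and so their bounds grow with $\log|G|$. The other standard method
is a plain random walk, which takes $n^{O(j)}$ steps to mix on $j$-tuples, as in
\cite{BBS}. We know of no earlier general bound that is polylogarithmic in the
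degree of the action.

We repeatedly replace a generating list by a sample of words in it, and show that
the spectral gap of the Schreier graph grows each time. The idea of alternately
powering and sparsifying a graph comes from \cite{RV,PS}, and the sampling
argument follows \cite{AR,SS}. Here, however, whole permutations must be sampled,
rather than single edges. The closest result is that of Hsieh, Lee, Mohanty,
Putterman and Zhang \cite{HLMPZ}, who sparsify Schreier graphs to a number of
generators polynomial in $\log(m|G|)$. If one only selects from the given
generators then $\log|G|$ cannot be dropped, as the $n-1$ adjacent transpositions
of $S_n$ show.

Our main new ingredient is Proposition~\ref{prop:word}. It says that the Laplacian
of a single long random word is dominated, up to a factor polylogarithmic in $m$,
by its expected size. The proof reduces an operator norm to the displacements of
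explicit test functions, and controls these by an entropy inequality of the kind
used in \cite{BDKY,SRS}.

Section~\ref{sec:algo} describes the algorithms. The main theorem is stated in
Section~\ref{sec:statement} and proved in Section~\ref{sec:proof}, using results
that are established in Sections~\ref{sec:prelim}--\ref{sec:block}.

\section{Algorithmic Application}\label{sec:algo}

Let $S=(s_1,\dots,s_d)$ be a list of group elements. A \emph{random $S$-letter} is
$s_i^{e}$, where $i\in\{1,\dots,d\}$ and $e\in\{1,-1\}$ are uniform and
independent. A \emph{random $S$-word of length $j$} is a product of $j$
independent random $S$-letters. Logarithms are natural.

Algorithm~\ref{alg:pr} is product replacement in the symmetric form studied in
\cite{Pak,LP}. We put $1$ in $X$ only to avoid a parity argument.

\begin{algorithm}[ht]
\caption{{\sc ProductReplacement}$(X,N,T)$}\label{alg:pr}
\KwData{A generating set $X$ with $1\in X$; integers $N\ge|X|$ and $T\ge1$.}
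Fill the slots $g_1,\dots,g_N$ with the elements of $X$, repeated cyclically\;
\For{$s=1,\dots,T$}{
choose a uniformly random ordered pair $(i,j)$ of distinct slots\;
replace $g_i$ by one of $g_ig_j$, $g_ig_j^{-1}$, $g_jg_i$, $g_j^{-1}g_i$, chosen uniformly\;}
\Return{the entry $g_i$ that was changed last}\;
\end{algorithm}

We also consider a variant with an \emph{accumulator}, after Leedham-Green and
Murray \cite{LM}. This is an extra element, initially $1$. After each step it is
multiplied on the right by a fresh random letter of the current list, and at the
end it is returned. Algorithm~\ref{alg:ex} is designed for the analysis, and has
better bounds.

\begin{algorithm}[ht]
\caption{{\sc Expand}$(X,m,\varepsilon)$}\label{alg:ex}
\KwData{A generating set $X$; a bound $m$ on the degree; $0<\varepsilon<1$.}
Set $\ell:=\lceil\log(4|X|m^3/\varepsilon)\rceil$, $\kappa:=3\cdot10^5\ell^4$,
$q:=128\kappa\ell$ and $S:=X$\;
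\For{$s=1,\dots,2\ell$}{
let $t$ be the least odd integer with $t\ge\max\{|S|,16\}$\;
replace $S$ by a list of $q$ independent random $S$-words of length $t$\;}
\Return{$S$}\;
\end{algorithm}

The first consequence of Theorem~\ref{thm:main} includes the groups of
\cite{LNP}, for every value of $k$.

\begin{corollary}\label{cor:sn}
Let $H=\la X\ra$ be a black box group, and let $\varphi$ be an unknown isomorphism
from $H$ to $A_n$ or $S_n$. Let $1\le j\le n-2$ and $0<\varepsilon<1$. Product
replacement, with a number of slots and steps polynomial in $|X|$, $j$, $\log n$
and $1/\varepsilon$, returns $h$ such that $\varphi(h)$ maps any given $j$-tuple
of distinct points to one that is within $\varepsilon$ of uniform in total
variation.
\end{corollary}

\begin{proof}
Adjoin $1$ to $X$ and apply Theorem~\ref{thm:short} to the action on $j$-tuples of
distinct points, which has degree at most $n^j$.
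\end{proof}

The second is an analogue of the Reachability Lemma of Babai and Szemer\'edi
\cite{BS}, with the degree of an action in place of the order of the group.

\begin{corollary}
Let $G=\la X\ra$ be finite and transitive on $m\ge3$ points, and put
$\ell=\log(m|X|)$. Any point can be mapped to any other by an element that has a
straight-line program of length $O(|X|\ell^5+\ell^{11})$ over $X$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main}(b) with $\varepsilon=1/2$.
\end{proof}

\section{Statement of the main theorem and notation}\label{sec:statement}

\begin{notation}\label{not}
From now on $G=\la X\ra$ is a finite group acting non-trivially on a set
$\Lambda$, and $m\ge\max\{|\Lambda|,3\}$. We give $\R^\Lambda$ its standard inner
product, and let $V$ be the subspace of functions that sum to zero on every
$G$-orbit. For $g\in G$ and a list $S$ of elements of $G$ we use the notation of
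Table~\ref{tbl}. All these operators preserve $V$. We write $A\preceq B$ if $B-A$
is positive semidefinite. Eigenvalues, norms and inequalities refer to $V$ unless
we say otherwise.

A random element $g$ of $G$ is \emph{$\delta$-uniform} if
\[
\bigl|\,|x^G|\cdot\Prob(x^g=y)-1\,\bigr|\le\delta
\qquad\text{for all }x\in\Lambda\text{ and }y\in x^G.
\]
\end{notation}

\begin{table}[ht]
\centering
\begin{tabular}{ll}
\toprule
$P_g$ & the operator $(P_gf)(x)=f(x^g)$, so that $P_{gh}=P_gP_h$\\
$L_g$ & $I-\frac12(P_g+P_g^{-1})$\\
$L_S$ & the average of $L_s$ over the entries $s$ of $S$\\
$M_S$ & $I-L_S$, the random walk operator of the Schreier graph\\
$\lambda(S)$ & the least eigenvalue of $L_S$ on $V$\\
$Q_{S,t}$ & the function $\min\{tx,1\}$ applied to $L_S$\\
$S$ is $B$-balanced & $L_s\preceq B\,L_S$ for every entry $s$ of $S$\\
\bottomrule
\end{tabular}
\caption{Operators attached to elements and lists}\label{tbl}
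\end{table}

\begin{theorem}\label{thm:main}
Put $c=1/150$. There is an absolute constant $C$ such that the following hold.

\medskip\noindent
{\rm(a)} Suppose that $1\in X$, that $N\ge(|X|\log m)^C$, and that
$T\ge CN\log(mN)$. Run {\sc ProductReplacement}$(X,N,T)$.
\begin{enumerate}
\item[(i)] If $T\le N^{1+c}$ then, with probability at least $1-N^{-c}$, the final
list $S$ satisfies $\|M_S\|\le31/32$.
\item[(ii)] If $T\le N^{1+c}$ then the output can be coupled with a
$(1/N)$-uniform element so that the two agree with probability at least $1-N^{-c}$.
\item[(iii)] With an accumulator, the conclusion of {\rm(ii)} holds with no upper
bound on $T$.
\end{enumerate}

\noindent
{\rm(b)} {\sc Expand}$(X,m,\varepsilon)$ uses $O(|X|\ell^5+\ell^{11})$ group
operations. With probability at least $1-\varepsilon$ its output $S$ satisfies
$\lambda(S)\ge1/8$. In that case $S$ yields independent $\varepsilon$-uniform
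elements at a cost of $O(\ell)$ operations each.
\end{theorem}

\begin{remark}\label{rem:main}
(a) Let $G=S_n$ act naturally, with $X=\{1,(1\,2),(1\,2\cdots n)\}$. Each step of
Algorithm~\ref{alg:pr} multiplies the expected total length of the entries, as
unreduced words in $X$, by $1+1/N$. So the output has expected length at most
$2e^{T/N}$. If $T\le\frac12N\log n$ then, with probability at least
$1-2n^{-1/4}$, it moves every point a cyclic distance of at most $n^{3/4}$. Thus
order $N\log n$ steps are necessary.

(b) We have not optimised the constants, and $C$ is far too large to account for
the few slots used in practice. Our proof does not apply to bounded $N$.

(c) The theorem does not control long cycles. In particular we do not prove that a
polylogarithmic run returns $n$-cycles with the frequency that the algorithm
{\sc FindMCycle} of \cite{LNP} requires.
\end{remark}

\section{Proof of the Main Theorem}\label{sec:proof}

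In both algorithms we follow the growth of $\lambda(S)$. The estimate for one
round of {\sc Expand} is Proposition~\ref{prop:many}, and the corresponding
estimate for product replacement is Proposition~\ref{prop:block}.

\begin{proof}[Proof of Theorem~$\ref{thm:main}$(b)]
By Lemma~\ref{lem:basic}(c) we have $\lambda(X)\ge1/(2|X|m^2)$. Hence
$\ell\ge\log(2m/\lambda(S))$ as long as $\lambda(S)$ is at least this large. Every
list $S$ is $|S|$-balanced, so Proposition~\ref{prop:many} applies to each round,
with $u=t$. Except with probability $me^{-4\ell}\le e^{-3\ell}$, the new list $S'$
satisfies
\[
\lambda(S')\ge\tfrac18\min\{t\lambda(S),1\}\ge\min\{2\lambda(S),\tfrac18\}.
\]
Since $4^\ell\lambda(X)\ge1$, the final list has $\lambda(S)\ge1/8$, except with
probability $2\ell e^{-3\ell}\le\varepsilon$. The first round costs $O(q|X|)$
operations and each later round costs $O(q^2)$, where $q=O(\ell^5)$.

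Suppose that $\lambda(S)\ge1/8$. Let $g$ be a product of $16\ell$ independent
factors, each equal to $1$ with probability $1/2$ and to a random $S$-letter
otherwise. Then $\E P_g=(I-L_S/2)^{16\ell}$ has norm at most
$(15/16)^{16\ell}\le\varepsilon/m$. By Lemma~\ref{lem:basic}(d), $g$ is
$\varepsilon$-uniform.
\end{proof}

For part (a), and in Sections~\ref{sec:trace} and~\ref{sec:block}, we use the
parameters
\begin{equation}\label{eq:par}
\begin{gathered}
t=\lfloor N^{1/60}\rfloor,\qquad u=t^{14},\qquad q=t^{15},\qquad
T_0=\lceil6N\log t\rceil,\\
\lambda_0=\frac1{4|X|m^2},\qquad \ell=\lceil\log(2mN/\lambda_0)\rceil,\qquad
\kappa=3\cdot10^5\ell^4 .
\end{gathered}
\end{equation}
We take $C\ge300$. As $|X|\log m\ge2$ we have $N\ge2^C$, so by increasing $C$ we
may assume that $N$ is large. Implied constants do not depend on $C$. Both $|X|$
and $\log m$ are at most $N^{1/300}$, and therefore
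\begin{equation}\label{eq:small}
|X|=o(t),\qquad \log(mN)=o(t),\qquad \kappa=O(N^{1/75})=o(t).
\end{equation}
Also $C\le\log_2N$, so $\lceil CN\log(mN)\rceil\le N^{1+c}$. Hence
Theorem~\ref{thm:short} follows from part (a)(ii).

A \emph{block} is a run of $\tau$ consecutive steps, where $T_0\le\tau\le2T_0$.
A list $S$ of length $N$ is \emph{good} if
\[
S\text{ is $u$-balanced},\qquad M_S\succeq-(1-1/t)I,\qquad \lambda(S)\ge\lambda_0 .
\]

\begin{proof}[Proof of Theorem~$\ref{thm:main}$(a)]
In the initial list $S$ each element of $X$ fills at least $N/(2|X|)$ slots. So
$S$ is $2|X|$-balanced and $L_S\succeq\frac12L_X$. The slots holding $1$ give
$I+M_S\succeq I/|X|$. By (\ref{eq:small}) and Lemma~\ref{lem:basic}(c), $S$ is good.

Put $b=\lceil2\log(1/\lambda_0)/\log t\rceil$ and $T_1=bT_0$. Then
$T_1=O(N\log(mN))$, and we choose $C$ so that $T_1+T_0+N\le CN\log(mN)$.

\medskip\noindent
\emph{Proof of (i).} Let $T_1\le T'\le N^{1+c}$. Divide the first $T'$ steps into
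$\lfloor T'/T_0\rfloor$ blocks. There are at least $b$ and at most $N^c$ of them.
By Proposition~\ref{prop:block}, except with probability
$O(N^c/t)=O(N^{-1/100})$, each block takes a good list $S$ to a good list $S'$ with
\[
M_{S'}\succeq-\tfrac{15}{16}I,\qquad
\lambda(S')\ge\min\{\sqrt t\,\lambda(S),\tfrac1{32}\}.
\]
As $t^{b/2}\lambda_0\ge1$, the list $S$ at time $T'$ satisfies
\begin{equation}\label{eq:gap}
\Prob\bigl(\|M_S\|>31/32\bigr)=O(N^{-1/100}).
\end{equation}
Taking $T'=T$ proves (i).

\medskip\noindent
\emph{Proof of (ii).} Condition on the list $S=(g_1,\dots,g_N)$ at time
$T-T_0-1$, and suppose that $\|M_S\|\le31/32$. Condition also on the slot $i$ that
is changed at step $T$. Let $W_1,\dots,W_N$ be the words describing the next $T_0$
steps, as in Section~\ref{sec:trace}. The output is the value at $S$ of a word $W$
of the form $W_iW_j^{\pm1}$ or $W_j^{\pm1}W_i$, where $j\ne i$ is independent of
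those steps. By Lemma~\ref{lem:trace}(a) and (c), with probability $1-O(1/t)$ the
word $W$ is read-once and has length between $2t$ and $2u$. It contains the letter
$y_i$.

By the symmetry noted in Section~\ref{sec:trace}, the distribution of $W$ is
invariant under the signed permutations that fix $y_i$. Condition on the orbit of
$W$ under these, and suppose that $W$ is as just described. Its other letters then
form a uniform sample without replacement from the other slots, with independent
signs. So, except with probability $(2u)^2/N$, we can couple the output with
$g^*=w'g_iw''$, where $w'$ and $w''$ are independent random $S$-words of total
length at least $t$. By (\ref{eq:small}), the conditional expectation of $P_{g^*}$
has norm at most $(31/32)^t\le1/(mN)$.

If $S$ or $W$ is not as we supposed, let $g^*$ be uniform in $G$, so that
$P_{g^*}$ has conditional expectation $0$ on $V$. Then $g^*$ is $(1/N)$-uniform by
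Lemma~\ref{lem:basic}(d). By (\ref{eq:gap}) it differs from the output with
probability $O(N^{-1/100})$.

\medskip\noindent
\emph{Proof of (iii).} Condition on all the moves, and let $M_s$ be the random
walk operator of the list at time $s$. The accumulator $h$ satisfies
$\E P_h=M_1M_2\cdots M_T$, and each factor has norm at most $1$. One step changes
$M_s$ by at most $2/N$ in norm. So if $\|M_{T_1}\|\le31/32$ then
$\|M_s\|\le63/64$ for $T_1\le s\le T_1+N/128$, and
$\|\E P_h\|\le(63/64)^{N/128}\le1/(mN)$. We conclude as in (ii), using
(\ref{eq:gap}) with $T'=T_1$.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

In Sections~\ref{sec:prelim}--\ref{sec:words} the symbols $t,u,q,\ell$ are not
tied to (\ref{eq:par}).

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(a)] We have $\la f,L_gf\ra=\frac12\|P_gf-f\|^2$. Hence
$0\preceq L_g=L_{g^{-1}}\preceq2I$ and $L_{gh}\preceq2L_g+2L_h$.
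\item[(b)] If $w$ is a random $S$-word of length $j$, then $\E P_w=M_S^j$ and
$\E L_w=I-M_S^j\preceq jL_S$.
\item[(c)] $\lambda(X)\ge1/(2|X|m^2)$.
\item[(d)] If $\|\E P_g\|\le\delta/m$ then $g$ is $\delta$-uniform.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds because $P_g$ is orthogonal. Part (b) follows from independence and
the inequality $1-x^j\le j(1-x)$ on $[-1,1]$.

For (c), let $f\in V$ and let $f_O$ be its restriction to an orbit $O$. Some
$x\in O$ has $|f(x)|\ge\|f_O\|/\sqrt m$, and some $y\in O$ has $f(x)f(y)\le0$.
Join $x$ to $y$ by a simple path in the Schreier graph of $X$. By the
Cauchy--Schwarz inequality, the squared differences of $f$ along the path sum to
at least $\|f_O\|^2/m^2$. Now sum over the orbits and use (a).

For (d), the projection $f$ to $V$ of the indicator function of $y$ has norm at
most $1$. For $x\in y^G$ we have $(\E P_gf)(x)=\Prob(x^g=y)-1/|x^G|$.
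\end{proof}

We use the matrix Chernoff inequality in the following form
\cite[Theorem~1.1]{Tropp}.

\begin{lemma}\label{lem:chernoff}
Let $Y_1,\dots,Y_q$ be independent random symmetric operators on a space of
dimension at most $m$. Suppose that $0\preceq Y_i\preceq KI$ and
$\sum_i\E Y_i\succeq\mu I$. Then $\sum_iY_i\succeq\frac12\mu I$ with probability
at least $1-me^{-\mu/(8K)}$.
\end{lemma}

The operators $P_g$ also act on vector-valued functions $\Psi:\Lambda\to\R^\Lambda$,
with $\|\Psi\|^2=\sum_x\|\Psi(x)\|^2$. Define the \emph{displacement}
$|g|_\Psi=\|P_g\Psi-\Psi\|$. It satisfies $|g^{-1}|_\Psi=|g|_\Psi$ and
$|gh|_\Psi\le|g|_\Psi+|h|_\Psi$. The next proof is the classical argument of
Ottaviani and Hoffmann-J{\o}rgensen.

\begin{lemma}\label{lem:tail}
Let $S$ be $B$-balanced, and suppose that a random $S$-letter $\sigma$ satisfies
$\E|\sigma|_\Psi^2\le\eta$, where $\eta>0$. Let $u\ge B$, and let $w$ be a random
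$S$-word of length at most $u$. Then, for every positive integer $r$,
\[
\Prob\bigl(|w|_\Psi>7r\sqrt{u\eta}\,\bigr)\le7^{-r}.
\]
\end{lemma}

\begin{proof}
The inequalities $L_s\preceq BL_S$ and $I-M_S^j\preceq jL_S$ hold on all of
$\R^\Lambda$, since each side vanishes on $G$-invariant functions. Apply them to
the coordinates of $\Psi$. The first shows that each letter has displacement at
most $\sqrt{u\eta}$. The second, with Markov's inequality, shows that a random word
of length at most $u$ has displacement greater than $a:=\sqrt{8u\eta}$ with
probability at most $1/8$.

Let $p$ be the probability that some prefix of $w$ has displacement greater than
$2a$. Given the first such prefix, the rest of $w$ has displacement at most $a$
with probability at least $7/8$, and then $|w|_\Psi>a$. Hence $7p/8\le1/8$, that
is, $p\le1/7$.

Now read $w$ from the left, ending a segment as soon as its displacement exceeds
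$2a$. By the bound on $p$, applied afresh after each segment, the probability of
completing $r$ segments is at most $7^{-r}$. Every segment, complete or not, has
displacement at most $2a+\sqrt{u\eta}\le7\sqrt{u\eta}$. If fewer than $r$ are
completed then $w$ consists of at most $r$ segments.
\end{proof}

\section{Test functions and entropy}\label{sec:entropy}

Fix a list $S$ and a number $\theta>0$. In this section operators act on all of
$\R^\Lambda$, we write $L=L_S$ and $M=M_S$, and $\sigma$ is a random $S$-letter. Put
\[
R=R_\theta=\theta(\theta I+L)^{-1}=\theta\sum_{j\ge0}(1+\theta)^{-j-1}M^j .
\]
This is a symmetric stochastic matrix. Its row $p_x=R(x,\cdot)$ is a probability
distribution whose support is the $\la S\ra$-orbit of $x$. Let
$\psi_x=\sqrt{p_x}$. This is a unit vector in $\R^\Lambda$, and
$\psi_x(z)=\psi_z(x)$. For each $z\in\Lambda$ define the test function
\[
\Psi_z=\Psi_{z,\theta}:\Lambda\to\R^\Lambda,\qquad \Psi_z(x)=\psi_z(x)\,\psi_x .
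\]
Write $d_g(x)=\|\psi_{x^g}-\psi_x\|^2$, so that $0\le d_g(x)\le2$. Expanding the
square gives
\begin{equation}\label{eq:expand}
|g|_{\Psi_z}^2=\sum_x\bigl(\psi_z(x^g)-\psi_z(x)\bigr)^2
+\sum_x\psi_z(x^g)\,\psi_z(x)\,d_g(x).
\end{equation}

First we show that these few functions control an operator norm, for every $g$.

\begin{lemma}\label{lem:norm}
For all $g\in G$ we have $\|(P_g-I)R\|\le2\max_z|g|_{\Psi_z}$.
\end{lemma}

\begin{proof}
Let $f\in\R^\Lambda$. Then
\[
\bigl((P_g-I)Rf\bigr)(x)=\sum_z\bigl(\psi_{x^g}(z)-\psi_x(z)\bigr)
\bigl(\psi_{x^g}(z)+\psi_x(z)\bigr)f(z).
\]
Apply the Cauchy--Schwarz inequality, sum over $x$, and use the symmetry of $R$.
This gives
\[
\|(P_g-I)Rf\|^2\le\sum_zf(z)^2\sum_xd_g(x)\bigl(\psi_z(x^g)+\psi_z(x)\bigr)^2 .
\]
For $a,b\ge0$ and $0\le d\le2$ we have
$d(a+b)^2=d(a-b)^2+4abd\le4\bigl((a-b)^2+abd\bigr)$. By (\ref{eq:expand}) the inner
sum is therefore at most $4|g|_{\Psi_z}^2$.
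\end{proof}

Next we show that a random letter moves each test function very little.

\begin{lemma}\label{lem:energy}
For all $z\in\Lambda$ we have $\E|\sigma|_{\Psi_z}^2\le2\theta\log m$.
\end{lemma}

\begin{proof}
Let $\calH(x)=-\sum_yp_x(y)\log p_x(y)$, so that $0\le\calH(x)\le\log m$. Let
$\mathbf 1_x$ be the indicator function of $x$. The identity
$(\theta I+L)R=\theta I$ gives
\begin{equation}\label{eq:res}
Lp_z=\theta(\mathbf 1_z-p_z),\qquad
(1+\theta)p_x=\theta\mathbf 1_x+\E\,p_{x^\sigma}.
\end{equation}
We bound the two sums in (\ref{eq:expand}) separately.

For the first sum we work on the support of $p_z$, and use the inequality
$4(\sqrt a-\sqrt b)^2\le(a-b)(\log a-\log b)$. Its expectation is at most
\[
\tfrac12\la Lp_z,\log p_z\ra=\tfrac12\theta\bigl(\log p_z(z)+\calH(z)\bigr)
\le\tfrac12\theta\log m .
\]

For the second sum put $\Gamma(x)=\E\,d_\sigma(x)$. For probability distributions
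$p$ and $p'$ with the same support, the inequality $\log s\ge2(1-s^{-1/2})$ gives
$\sum p'\log(p'/p)\ge\|\sqrt{p'}-\sqrt p\|^2$. Pairing the second identity of
(\ref{eq:res}) with $-\log p_x$, we obtain
\begin{align*}
(1+\theta)\calH(x)&=-\theta\log p_x(x)+\E\,\calH(x^\sigma)
+\E\sum_yp_{x^\sigma}(y)\log\frac{p_{x^\sigma}(y)}{p_x(y)}\\
&\ge(M\calH)(x)+\Gamma(x).
\end{align*}
Thus $\Gamma\le(\theta I+L)\calH$ pointwise. As $R$ has non-negative entries, it
follows that $R\Gamma\le\theta\calH$ pointwise. Now
$\psi_z(x^\sigma)\psi_z(x)\le\frac12(p_z(x^\sigma)+p_z(x))$, and $\sigma^{-1}$ has
the same distribution as $\sigma$. So the expectation of the second sum is at most
\[
\sum_xp_z(x)\Gamma(x)=(R\Gamma)(z)\le\theta\log m.\qedhere
\]
\end{proof}

\section{Bounding random words}\label{sec:words}

In this section $S$ is a $B$-balanced list with $\lambda=\lambda(S)>0$. We let
$\ell$, $t$ and $u$ be positive integers with
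\[
\ell\ge\log(2m/\lambda),\qquad u\ge\max\{B,t\},
\]
and put $\kappa=3\cdot10^5\ell^4$, $L=L_S$ and $Q=Q_{S,t}$. Since $\lambda\le2$ we
have $m\le e^\ell$.

For a word $w$ of length $u$ the triangle inequality gives only
$L_w\preceq u^2BL$, whereas $\E L_w\preceq uL$. The next result closes this gap up
to a logarithmic power, and $B$ has disappeared from the bound.

\begin{proposition}\label{prop:word}
Let $w$ be a random $S$-word of length at most $u$. With probability at least
$1-e^{-6\ell}$,
\[
L_w\preceq\tfrac12\kappa u\,L\qquad\text{and}\qquad L_w\preceq\frac{\kappa u}t\,Q .
\]
\end{proposition}

\begin{proof}
Put $\theta_j=2^{1-j}$ for $0\le j<3\ell$. The intervals $(\theta_j/2,\theta_j]$
cover the spectrum of $L$ on $V$. Apply Lemma~\ref{lem:tail} to each
$\Psi_{z,\theta_j}$, with $r=5\ell$ and with $\eta=2\theta_j\ell$, as
Lemma~\ref{lem:energy} allows. There are at most $3\ell m\le e^{3\ell}$ such
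functions, and $7^{-5\ell}\le e^{-9\ell}$. So, except with probability
$e^{-6\ell}$, we have $|w|_{\Psi_{z,\theta_j}}^2\le2450\,\ell^3u\theta_j$ for all
$z$ and $j$. Assume this. By Lemma~\ref{lem:norm},
\[
\|(P_w-I)R_{\theta_j}\|^2\le9800\,\ell^3u\theta_j\qquad(0\le j<3\ell).
\]

Write $f\in V$ as $\sum_jf_j$, where $f_j$ lies in the spectral subspace of $L$ for
$(\theta_j/2,\theta_j]$. On that subspace the eigenvalues of $R_{\theta_j}$ are at
least $1/2$. Hence $f_j=R_{\theta_j}h_j$ with $\|h_j\|\le2\|f_j\|$, and
\[
\|(P_w-I)f_j\|^2\le39200\,\ell^3u\theta_j\|f_j\|^2\le78400\,\ell^3u\la f_j,Lf_j\ra .
\]
The Cauchy--Schwarz inequality over the $3\ell$ values of $j$ gives
$\|(P_w-I)f\|^2\le\kappa u\la f,Lf\ra$. This is the first assertion.

For the second, write $f=f'+f''$, where $f'$ lies in the spectral subspace on which
$tL\preceq I$ and $f''$ is orthogonal to it. Then
\[
\la f,L_wf\ra\le2\la f',L_wf'\ra+2\la f'',L_wf''\ra
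\le\kappa u\la f',Lf'\ra+4\|f''\|^2\le\frac{\kappa u}t\la f,Qf\ra.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:many}
Let $w_1,\dots,w_q$ be independent random $S$-words with given lengths in $[t,u]$.
Suppose that all the lengths are odd, or that $M_S\succeq-(1-1/t)I$. Then
\[
\sum_{i=1}^qL_{w_i}\succeq\frac q8\,Q
\]
with probability at least $1-m\exp\bigl(-qt/(32\kappa u)\bigr)$.
\end{proposition}

\begin{proof}
Let $x$ be an eigenvalue of $M_S$, and let $j$ be one of the lengths. If $x\ge0$
then $1-x^j\ge1-e^{-t(1-x)}\ge\frac12\min\{t(1-x),1\}$. If $x<0$ then either
hypothesis gives $1-x^j\ge1/2$. Hence $\E L_{w_i}\succeq\frac12Q$, by
Lemma~\ref{lem:basic}(b).

Put $Z_i=Q^{-1/2}L_{w_i}Q^{-1/2}$. Then $\E Z_i\succeq\frac12I$, and
$\|Z_i\|\le4/\lambda\le e^\ell$. Let $Y_i=Z_i$ if $\|Z_i\|\le\kappa u/t$, and
$Y_i=0$ otherwise. By Proposition~\ref{prop:word},
$\E Y_i\succeq(\frac12-e^{-5\ell})I\succeq\frac14I$. Now apply
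Lemma~\ref{lem:chernoff} with $K=\kappa u/t$ and $\mu=q/4$, and use
$Z_i\succeq Y_i$.
\end{proof}

\section{Tracing the slots}\label{sec:trace}

We return to the parameters (\ref{eq:par}), and consider a block of $\tau$ steps.
Thus $6N\log t\le\tau\le13N\log t$. Apply its moves to formal letters
$y_1,\dots,y_N$, without cancellation. This gives words $W_1,\dots,W_N$ such that
the block takes a list $S$ to $(W_1(S),\dots,W_N(S))$. A word is \emph{read-once}
if no index occurs in it twice.

A \emph{signed permutation} permutes the slots and inverts some of the entries.
Conjugation by a signed permutation permutes the $4N(N-1)$ possible moves, and so
preserves the distribution of a sequence of moves.

\begin{lemma}\label{lem:trace}
\begin{enumerate}
\item[(a)] For each $i$, the word $W_i$ has length less than $t$ with probability
at most $1/t$.
\item[(b)] With probability $1-O(1/t)$, every $W_i$ is a concatenation of at most
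two read-once words, each of length at most $u$.
\item[(c)] Let $J$ be a given set of at most $q$ slots. With probability
$1-O(1/t)$, the words $W_i$ for $i\in J$ have length at most $u$ and their
concatenation is read-once.
\end{enumerate}
\end{lemma}

\begin{proof}
For a set $J$ of slots, we build the words $W_i$ with $i\in J$ by starting from
the letters $y_i$ and reading the moves backwards. A move that multiplies slot $a$
by slot $b$ substitutes $y_ay_b^{\pm1}$ or $y_b^{\pm1}y_a$ for $y_a$. Let $A$ be
the set of indices that currently occur. Call the move a \emph{collision} if
$a,b\in A$. Any other move either changes nothing or introduces a new index, so it
takes read-once subwords to read-once subwords. If $|A|=k$, the next move enlarges
$A$ with probability $k(N-k)/(N(N-1))\le k/N$, and is a collision with probability
at most $k^2/N^2$.

(a) Take $J=\{i\}$. Let $\phi(k)=1/k$ for $k<t$, and $\phi(k)=0$ otherwise. If
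$|A|=k<t$ then one move decreases $\phi(|A|)$, in expectation, by at least
\[
\frac{k(N-k)}{N(N-1)}\cdot\frac1{k(k+1)}\ge\frac{\phi(k)}{3N}.
\]
So at the end $\E\,\phi(|A|)\le e^{-\tau/(3N)}\le t^{-2}$, and
$\Prob(|A|<t)\le1/t$.

(b) Again take $J=\{i\}$. Put $r=\lfloor t/3\rfloor$ and
$F(k)=k(k+1)\cdots(k+r-1)$. Since $F(k+1)-F(k)=rF(k)/k$, each move multiplies
$\E F(|A|)$ by at most $1+r/N$. At the end $\E F(|A|)\le r!\,t^{13r}$, and so
\[
\Prob(|A|>u)\le r!\,t^{13r}/u^r\le3^{-r}.
\]
The probability of two collisions while $|A|\le u$ is at most $(\tau u^2/N^2)^2$.
Summing over the $N$ slots gives
\[
N3^{-r}+169\,t^{56}(\log t)^2/N=O(1/t).
\]
Outside this event, each slot has $|A|\le u$ throughout and has at most one
collision. Until that collision its word is read-once. Just after it, exactly one
index occurs twice, and we cut the word between the two occurrences. Both pieces
remain read-once, and so have length at most $u$.

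(c) The set $A$ for $J$ is the union of the sets for its members. By the proof of
(b), with probability $1-O(1/t)$ each of these has size at most $u$, and then
$|A|\le qu$. The probability of a collision while $|A|\le qu$ is at most
$\tau(qu)^2/N^2\le13\,t^{58}(\log t)/N=O(1/t)$.
\end{proof}

\section{Bounding one block}\label{sec:block}

\begin{proposition}\label{prop:block}
Let $S$ be a good list, and let $S'=(g_1',\dots,g_N')$ be obtained from it by one
block. With probability $1-O(1/t)$ the list $S'$ is good, and
\[
M_{S'}\succeq-\tfrac{15}{16}I,\qquad
\lambda(S')\ge\tfrac1{32}\min\{t\lambda(S),1\}.
\]
\end{proposition}

\begin{proof}
Write $Q=Q_{S,t}$. The results of Section~\ref{sec:words} apply to $S$, with $B=u$.
Applying a signed permutation before the block has the same effect, in
distribution, as applying it afterwards, and the latter does not affect the
conclusions. So we may assume that $g_i'=W_i(S^\pi)$, where $\pi$ is a uniformly
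random signed permutation that is independent of the moves.

Given the moves, any set of at most $qu$ distinct letters receives values
distributed as independent random $S$-letters, conditioned on coming from distinct
slots. That condition has probability at least $1-(qu)^2/N\ge1/2$. Consequently:
\begin{quote}
$(*)$\quad an event concerning at most $qu$ distinct letters has at most twice the
probability that it has for independent random $S$-letters.
\end{quote}

\noindent\emph{The gap.}
Fix a set $J$ of $q$ slots. We claim that, with probability $1-O(1/t)$,
\begin{equation}\label{eq:J}
\frac1q\sum_{i\in J}L_{g_i'}\succeq\frac1{16}Q
\qquad\text{and}\qquad
\frac1q\sum_{i\in J}(2I-L_{g_i'})\succeq\frac18I .
\end{equation}
By Lemma~\ref{lem:trace}(a) and (c) and Markov's inequality, with probability
$1-O(1/t)$ there is $J'\subseteq J$, with $|J'|\ge q/2$, such that the words $W_i$
for $i\in J'$ have lengths in $[t,u]$ and have a read-once concatenation. Condition
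on moves for which this holds. All terms in (\ref{eq:J}) are positive semidefinite,
so we may discard those with $i\notin J'$. By $(*)$ we may treat the remaining
$g_i'$ as independent random $S$-words.

By Proposition~\ref{prop:many}, the first inequality of (\ref{eq:J}) then fails with
probability at most $m\exp(-t^2/(64\kappa))$. A random $S$-word $w$ of length
$j\ge t$ satisfies $\E(2I-L_w)=I+M_S^j\succeq\frac12I$, because $S$ is good. So by
Lemma~\ref{lem:chernoff}, with $K=2$ and $\mu=q/4$, the second inequality fails with
probability at most $me^{-q/64}$. Both bounds are $O(1/t)$ by (\ref{eq:small}), and
the claim follows.

By Markov's inequality again, with probability $1-O(1/t)$ at least half of all the
$q$-element sets $J$ satisfy (\ref{eq:J}). Averaging over all $J$ gives
\begin{equation}\label{eq:new}
L_{S'}\succeq\tfrac1{32}Q,\qquad I+M_{S'}\succeq\tfrac1{16}I .
\end{equation}
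These imply the two inequalities in the statement. They also give
$\lambda(S')\ge\lambda_0$ and $M_{S'}\succeq-(1-1/t)I$.

\medskip\noindent\emph{Balance.}
By Lemma~\ref{lem:trace}(b), with probability $1-O(1/t)$ each $W_i$ splits into at
most two read-once pieces of length at most $u$. By Proposition~\ref{prop:word} and
$(*)$, except with probability $4Ne^{-6\ell}=O(1/t)$, the value $w$ of every piece
satisfies $L_w\preceq(\kappa u/t)Q$. Then Lemma~\ref{lem:basic}(a), together with
(\ref{eq:new}) and (\ref{eq:small}), gives
\[
L_{g_i'}\preceq\frac{4\kappa u}t\,Q\preceq\frac{128\kappa}t\,u\,L_{S'}\preceq u\,L_{S'}
\qquad(1\le i\le N).
\]
Thus $S'$ is $u$-balanced, and hence good.
\end{proof}

\end{document}
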